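\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\bL}{\mathbb L}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dbar}{\overline\partial}
\DeclareMathOperator{\Res}{Res}
\numberwithin{equation}{section}

\title{Anticanonical divisors and semipositivity in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $D$ be a compact pluri-anticanonical divisor with K\"ahler components in a complex manifold $M$. We prove that $\cO_M(D)$ is unitary flat near $D$ if and only if it is unitary flat on $D$. The dimension, singularities and multiplicities are arbitrary, and no arithmetic condition is imposed. When $D$ is smooth and anticanonical, we also prove that $K_M^{-1}$ is Hermitian semipositive whenever the normal bundle of $D$ is numerically semiample.
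\end{abstract}
\maketitle

\section{Introduction}

\subsection{Divisors with flat normal bundle}
Let $M$ be a connected complex manifold of dimension $n\geq2$, and let $D\neq0$ be an effective divisor with compact support $|D|$. We regard $D$ as a complex subspace of $M$, possibly singular and non-reduced, with normal bundle $N_D:=\cO_M(D)|_D$. A line bundle is \emph{flat} if it can be defined by locally constant transition functions of modulus one, and ``near $D$'' means on some neighborhood of $|D|$. If $N_D$ is flat, must $\cO_M(D)$ be flat near $D$?

Ueda \cite{Ue} found two ways in which this can fail. There may be an obstruction at finite order. If there is none, that is, if $\cO_M(D)|_{mD}$ is flat for every $m$, we call $D$ \emph{formally flat}. The formal solution may then still diverge because of small divisors. Chen--Filip--Sun--Tosatti--Zhang \cite[Theorem 1.1]{CFSTZ} proved that neither failure occurs for a smooth anticanonical curve in a surface. Koike \cite{Ko1} had earlier treated anticanonical cycles in rational surfaces. Since then, Koike--Takakura \cite[Corollary 1.2]{KT1} have proved convergence for smooth formally flat hypersurfaces of compact K\"ahler manifolds. Koike \cite{Ko3} has proved it for reduced singular curves under torsion or Diophantine hypotheses.

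Our main result answers the question for anticanonical divisors of any dimension and with any singularities.

\begin{theorem}\label{thm:flat}
Assume that the irreducible components of $|D|$ are K\"ahler spaces. Assume also that $D\in|K_M^{-k}|$ for some $k\geq1$ or, more generally, that
\begin{equation}\label{eq:hyp}
K_M^{p}\otimes\cO_M(qD)\ \text{ is flat near $D$, for some integers $p\geq1$ and $q\leq p$.}
\end{equation}
Then $\cO_M(D)$ is flat near $D$ if and only if $N_D$ is flat. In this case $\cO_M(D)$ is Hermitian semipositive on $M$.
\end{theorem}

The manifold $M$ need not be compact or K\"ahler, and formal flatness is part of the conclusion. The assumption on the components is automatic when $n=2$. The case of a smooth anticanonical curve is \cite[Theorem 1.1]{CFSTZ}.

\begin{remark}\label{rem:sharp}
The hypotheses are sharp in the following senses. The theorem fails with $q/p=1+1/j$, for every $j\geq1$. It fails for anticanonical curves if $N_D$ is only assumed flat on the reduced space $|D|$. Without the K\"ahler assumption, it fails for a smooth anticanonical divisor in a fourfold. The examples are in Section \ref{sec:examples}.
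\end{remark}

\subsection{Semipositive Ricci curvature}
By Yau's theorem \cite{Ya}, a compact K\"ahler manifold has a K\"ahler metric of nonnegative Ricci curvature exactly when $K_M^{-1}$ is Hermitian semipositive. In numerical dimension one, this can be read off from any one pluri-anticanonical divisor.

\begin{corollary}\label{cor:ricci}
Let $(M,\omega)$ be compact K\"ahler with $c_1(M)^2\cdot[\omega]^{n-2}=0$, and let $0\neq D\in|K_M^{-k}|$ with $k\geq1$. Then $M$ has a K\"ahler metric of nonnegative Ricci curvature if and only if $K_M|_D$ is flat.
\end{corollary}

For smooth divisors we can go beyond flat normal bundles. Call $N_D$ \emph{numerically semiample} if $N_D^k\otimes\psi$ is globally generated for some $k\geq1$ and some flat $\psi$.

\begin{theorem}\label{thm:smooth}
Let $M$ be a complex manifold and let $D\in|K_M^{-1}|$ be smooth, compact and K\"ahler. If $N_D$ is numerically semiample, then $K_M^{-1}$ is Hermitian semipositive.
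\end{theorem}

Here $K_D$ is trivial. On a compact K\"ahler manifold with trivial canonical bundle, every nef line bundle is numerically semiample: this is classical for tori and K3 surfaces, and in general it is a special case of the main theorem of the preprint \cite{OA}. The next statement follows at once. For $n\geq4$ it relies on \cite{OA}, which is used nowhere else in this paper.

\begin{corollary}\label{cor:nef}
If $D\in|K_M^{-1}|$ is smooth, compact and K\"ahler, then $K_M^{-1}$ is Hermitian semipositive if and only if $N_D$ is nef.
\end{corollary}

For the blowup of $\mathbb P^2$ at nine points of a smooth cubic, this is the question of Demailly--Peternell--Schneider \cite{DPS} that was settled in \cite{CFSTZ}. We do not prove a version of Theorem \ref{thm:smooth} for singular divisors whose normal bundle is not flat.

\subsection{Applications}
\subsubsection{Ueda theory}
The convergence argument also extends \cite[Corollary 1.2]{KT1} from smooth hypersurfaces to all divisors. Thus Ueda's type $(\gamma)$ does not occur in compact K\"ahler manifolds, even if singularities and multiplicities are allowed.

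\begin{theorem}\label{thm:gamma}
If $D$ is a formally flat effective divisor on a compact K\"ahler manifold $M$, then $\cO_M(D)$ is flat near $D$.
\end{theorem}

\subsubsection{Stein complements}
The following extends \cite[Corollary 1.7]{CFSTZ}.

\begin{corollary}\label{cor:stein}
In the setting of Theorem \ref{thm:flat}, if $N_D$ is flat then $M\setminus|D|$ is not Stein.
\end{corollary}

\subsection{Sketch of the proof}
Flatness of $N_D$ gives a smooth equation $y$ for $D$, with values in a flat bundle $\chi$, such that $a:=\dbar\log y$ vanishes on $D$. The Ueda obstruction is the class of $a$. We show by Hodge theory that its Serre dual space is spanned by forms $\xi$ which are products of the volume form, a fractional power of $y$, and a closed form. Such a form satisfies $\dbar\xi=c\,a\wedge\xi$, and $q\leq p$ forces $c\neq0$. The obstruction then vanishes by Stokes' theorem.

Now let $w$ be the formal solution. If it diverges, we find integers $m\to\infty$ for which the rescaled truncations of $w^{-m}$ tend to a nonzero constant, while $\chi^m$ tends to the trivial bundle along some direction $\gamma\neq0$. We apply Stokes' theorem to the products of these truncations with the forms $\xi$. The small divisor is a common factor in the resulting identity and cancels. In the limit $\gamma$ pairs to zero with every $\xi$, which contradicts Serre duality.

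\subsection{Relation to earlier methods}
The idea that a volume form compensates for small divisors is due to \cite{CFSTZ}. Their proof uses a cylindrical model for a smooth elliptic curve, and ours uses residues instead. The inverse series and majorants of Section \ref{sec:conv} go back to Ueda. The plan of controlling the constant term of $w^{-m}$ by its principal part is that of Koike--Takakura \cite{KT1}.

Lemma \ref{lem:key} is an instance of the principle that certain coherent cohomology groups come from topology; see \cite{St,EV}. Related arguments on infinitesimal neighborhoods were used by Levine \cite{Le}, Neeman \cite{Ne}, Miyaoka \cite{Mi} and Kawamata \cite{Ka}.

\section{Flat equations and residues}\label{sec:prelim}

Our theorems can be checked on each connected component of $|D|$, so we assume $|D|$ connected. We write $\cI$ for the ideal sheaf of the divisor under discussion and $s$ for its canonical section. We write $\cA^{\bullet,\bullet}$ for the sheaves of smooth forms, with $\cA=\cA^{0,0}$. For a line bundle $L$ near $D$, the groups $H^r(D,L)$ are computed by the fine resolution $\cA^{0,\bullet}(L)/\cI\cA^{0,\bullet}(L)$.

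The set $|D|$ is a deformation retract of arbitrarily small neighborhoods. Hence flat bundles on $D$ extend near $D$. They form the compact Lie group $H^1(|D|,U(1))$. For a closed imaginary $1$-form $\gamma$ near $D$, let $\exp\gamma$ be the trivial bundle with the connection $d+\gamma$.

By the maximum principle, a holomorphic section of a flat bundle on the reduced space $|D|$ is parallel. So flat structures are unique, and
\begin{equation}\label{eq:inj}
H^1(|D|,\ii\,\R)\longrightarrow H^1(D,\cO_D),\qquad \gamma\longmapsto\gamma^{0,1},\qquad\text{is injective.}
\end{equation}
Indeed, if $\gamma$ is in the kernel, then $\exp(t\gamma)$ is trivial for all real $t$.

\subsection{Flat equations}
A \emph{flat equation of order $m\geq1$} is a smooth section $y$ of a flat bundle $\chi$ near $D$ which locally has the form
\[
y=s_ie^{\varphi_i},\qquad \varphi_i\in\cI^m\cA,
\]
where $s_i$ is a holomorphic section of $\chi$ with divisor $D$. By a partition of unity, such a $y$ exists if and only if $\cO_M(D)|_{mD}\simeq\chi|_{mD}$. We have
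\[
\dbar y=ay,\qquad a:=\dbar\varphi_i\in\cI^m\cA^{0,1},\qquad \dbar a=0.
\]
Suppose that the class of $a$ in $H^1(D,\cI^m/\cI^{m+1})$ vanishes. Then $a-\dbar g\in\cI^{m+1}\cA^{0,1}$ for some $g\in\cI^m\cA$. By the Dolbeault lemma, $ye^{-g}$ is a flat equation of order $m+1$.

We will use two reductions. First, taking local roots shows that formal flatness and flatness near $D$ are unchanged when $D$ is replaced by a positive multiple. So for these two properties we may take $D$ \emph{primitive}, meaning that its multiplicities have greatest common divisor one.

Second, let $\pi:M'\to M$ be a composition of blowups over $|D|$ such that $E=\pi^*D$ has simple normal crossing support. Flat equations pull back to $M'$. Conversely, flatness near $E$ descends to $M$, because $\pi_*\cO_{M'}=\cO_M$ and $\pi_1(\pi^{-1}U)=\pi_1(U)$ for connected open $U$. For the same reason $H^1(|E|,\R)=H^1(|D|,\R)$. If the components of $|D|$ are K\"ahler, then so are those of $|E|$, since they are projective over compact K\"ahler spaces.

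\subsection{Residues}
Let $U$ be a neighborhood of $|D|$. Let $\beta$ be a smooth $(n,n-1)$-form on $U\setminus|D|$ such that $\dbar\beta$ extends smoothly to $U$. For $\theta\in C_c^\infty(U)$ equal to $1$ near $D$, put
\[
\Res\beta:=\int_{U\setminus|D|}\dbar(\theta\beta).
\]
By Stokes' theorem this is independent of $\theta$, and
\begin{equation}\label{eq:stokes}
\Res\beta=0\quad\text{if $\beta$ extends smoothly to $U$, or if $\beta$ is $\dbar$-exact on $U\setminus|D|$.}
\end{equation}
The residue is unchanged under pullback by $\pi$. On $H^{n-1}(D,K_M(D))$ it induces the trace map. Serre duality for the compact Gorenstein space $D$ \cite{RR} therefore says that
\begin{equation}\label{eq:serre}
H^1(D,L)\times H^{n-2}(D,K_M(D)\otimes L^{-1})\longrightarrow\C,\qquad(u,\xi)\longmapsto\Res(u\wedge\xi),
\end{equation}
is a perfect pairing.

\subsection{Patching metrics}
We describe Hermitian metrics by their weights. The following lemma is standard; compare \cite{Br}.

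\begin{lemma}\label{lem:patch}
Let $\{W_\alpha\}$ be a finite open cover of $|D|$. Let $h_\alpha$ be a smooth plurisubharmonic weight on $\cO_M(D)$, defined on a neighborhood of $\overline W_\alpha$ in $M$. Suppose that every point of $\partial W_\alpha$ lies in some $W_\beta$ with $h_\alpha<h_\beta$ at that point. Then $\cO_M(D)$ is Hermitian semipositive on $M$. In particular this holds if $\cO_M(D)$ is flat near $D$.
\end{lemma}

\begin{proof}
Pull back the cover by a retraction onto $|D|$. The strict inequalities persist near $D$, so the regularized maximum \cite[Chapter I, \S5.E]{De} of the $h_\alpha$ is a smooth plurisubharmonic weight $h$ near $D$. For $C\gg0$, the regularized maximum of $h-C$ and $\log|s|^2$ equals $\log|s|^2$ along the boundary of a small neighborhood of $|D|$. It therefore extends to $M$.
\end{proof}

\section{The formal solution}

\subsection{The key lemma}
We use Hodge theory on orbifolds \cite{Ba} in the following form.
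\begin{itemize}
\item[(H)] If $\cL$ is a flat orbifold line bundle on a compact K\"ahler orbifold $Y$, then each class in $H^r(Y,\cL)$ contains a unique $d$-closed $(0,r)$-form.
\end{itemize}
Recall that a compact K\"ahler manifold, with finite orders assigned to the components of a simple normal crossing divisor, is a K\"ahler orbifold.

\begin{lemma}\label{lem:key}
Let $E=\sum b_\alpha E_\alpha$ have compact connected simple normal crossing support, with K\"ahler components. Let $y$ be a flat equation of $E$, with $\dbar y=ay$, and let $\psi$ be a flat line bundle.
\begin{enumerate}
\item $H^r(E,\psi)$ is spanned by classes of smooth $\psi$-valued $(0,r)$-forms $v$, defined near $E$, such that
\begin{equation}\label{eq:monomial}
\dbar v=\mu\,a\wedge v\qquad\text{for some }\mu\in[0,1)\text{ depending on }v.
\end{equation}
\item If $E$ is primitive, then every element of $H^0(E,\psi)$ is a parallel section.
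\end{enumerate}
\end{lemma}

\begin{proof}
Let $b$ be a common multiple of the $b_\alpha$. The ideals $\cO_\mu:=\cO(-\lceil\mu E\rceil)$, for $\mu=0,\frac1b,\dots,1$, decrease from $\cO$ to $\cI$. Fix $\mu=j/b<1$, and let $U_\mu$ be the complement, in a neighborhood of $|E|$, of the components with $\mu b_\alpha\notin\Z$.

On $U_\mu$ the local branches of $y^\mu$, taken in flat frames, are smooth and differ by constants of modulus one. Their products with parallel sections of $\psi$ span a unitary local system. Let $\bL_\mu$ be its extension by zero. Since $s_i/s_{i'}\in1+\cI$, the rule $y^\mu\mapsto s_i^\mu$ defines a map of sheaves on $|E|$,
\begin{equation}\label{eq:lift}
\bL_\mu\longrightarrow\psi\otimes\cO_\mu/\cI.
\end{equation}

A class in $H^r(|E|,\bL_\mu)$ extends to a neighborhood. There it is represented by a closed $\bL_\mu$-valued form that vanishes near the removed components. Locally this form is $y^\mu v_0$ with $dv_0=0$. Its $(0,r)$-part $v$ satisfies \eqref{eq:monomial}, and it represents the image of the class in $H^r(E,\psi)$.

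We claim that
\begin{equation}\label{eq:onto}
H^r(|E|,\bL_\mu)\longrightarrow H^r(|E|,\psi\otimes\cO_\mu/\cO_{\mu+1/b})\quad\text{is surjective.}
\end{equation}
Granting this, take a class in $H^r(\psi\otimes\cO_\mu/\cI)$. After subtracting a class coming from \eqref{eq:lift}, it comes from $H^r(\psi\otimes\cO_{\mu+1/b}/\cI)$. By induction, the groups $H^r(|E|,\bL_\mu)$ span $H^r(E,\psi)$. This proves (1). If $E$ is primitive and $\mu>0$, then some component is removed, so $H^0(|E|,\bL_\mu)=0$ by connectedness. This proves (2).

To prove \eqref{eq:onto}, give the ambient manifold the orbifold structure of order $b/b_\alpha$ along $E_\alpha$. Then $E=bY$, where $Y$ is a reduced normal crossing divisor in each orbifold chart. The local frames $s_i^{j/b}$ make $\cL:=\psi\otimes\cO(-jY)|_Y$ a flat orbifold line bundle. Its sheaf of invariant holomorphic sections is $\psi\otimes\cO_\mu/\cO_{\mu+1/b}$, and its sheaf of invariant parallel sections is $\bL_\mu$.

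Let $Y_J$ be the intersections of components of $Y$. They are compact K\"ahler orbifolds. Taking invariants under a finite group is exact. So by the Mayer--Vietoris resolutions, the map \eqref{eq:onto} is induced by the projection of double complexes
\[
\bigoplus_{J\neq\emptyset}\cA^\bullet(Y_J,\cL)\longrightarrow\bigoplus_{J\neq\emptyset}\cA^{0,\bullet}(Y_J,\cL).
\]
(A summand is zero if the generic isotropy of $Y_J$ acts nontrivially on $\cL$.) The $d$-closed forms of type $(0,\bullet)$ are preserved by restriction, so they form a subcomplex of the left side. By (H), this subcomplex maps quasi-isomorphically to the right side. This proves \eqref{eq:onto}.
\end{proof}

\subsection{Vanishing of the obstructions}
Suppose that $K_M^p\otimes\cO_M(qD)$ is flat near $D$, and put $\tau=q/p$. Let $y=s_ie^{\varphi_i}$ be a flat equation. By taking $p$-th roots of units, choose local generators $\Omega_i$ of $K_M$ such that the $\Omega_i^ps_i^{-q}$ are flat unit frames. The forms $e^{\tau\varphi_i}\Omega_i$ have $p$-th powers $y^q\Omega_i^ps_i^{-q}$, so they differ by constants of modulus one. They therefore define a smooth nowhere vanishing $(n,0)$-form $\Omega$ near $D$, with values in a flat bundle $\kappa$, such that
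\begin{equation}\label{eq:Omega}
\dbar\Omega=\tau\,a\wedge\Omega.
\end{equation}

\begin{proposition}\label{prop:formal}
In the setting of Theorem \ref{thm:flat}, if $N_D$ is flat then $D$ is formally flat.
\end{proposition}

\begin{proof}
Let $y$ have order $m\geq1$. We must show that $a$ vanishes in $H^1(D,\cI^m/\cI^{m+1})$. Put $\psi=\chi^{m+1}\otimes\kappa^{-1}$. Multiplication by $y^{-m-1}\Omega$ identifies $\psi|_D$ with $K_M((m+1)D)|_D$. By \eqref{eq:serre}, it suffices to prove that
\[
\Res(a\wedge\xi)=0\qquad\text{for }\xi=y^{-m-1}\Omega\wedge v,\quad [v]\in H^{n-2}(D,\psi).
\]
Pull everything back to $M'$. By \eqref{eq:stokes}, the same formula defines a linear functional on $H^{n-2}(E,\psi)$. So we may assume that $v$ satisfies \eqref{eq:monomial}. Away from $|E|$ we then have
\[
\dbar\xi=(\tau+\mu-m-1)\,a\wedge\xi.
\]
The coefficient is negative, because $\tau\leq1\leq m$ and $\mu<1$. Hence $a\wedge\xi$ is $\dbar$-exact, and its residue vanishes.
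\end{proof}

\section{Convergence}\label{sec:conv}

In this section $E$ is as in Lemma \ref{lem:key}, and is primitive and formally flat. We make no assumption on the canonical bundle. Fix a flat equation $y$ of order one, with values in $\chi$ and with $\dbar y=ay$. Fix also a normed space $H$ of closed imaginary $1$-forms near $E$ that maps isomorphically onto $H^1(|E|,\ii\,\R)$.

\begin{proposition}\label{prop:div}
Suppose that $\cO(E)$ is not flat near $E$. Then $\chi$ is not torsion, and along some sequence $m\to\infty$ we have
\[
\chi^m\simeq\exp\gamma_m,\qquad \gamma_m\in H\setminus\{0\},\qquad\gamma_m\to0,
\]
with the following property. For each $\lambda\in\R$ there are a neighborhood $U$ of $|E|$, smooth functions $\phi_m$ on $U\setminus|E|$, and forms $r_m\in\cI\cA^{0,1}(U)$, such that
\begin{equation}\label{eq:phi}
\dbar\phi_m=(\gamma_m^{0,1}+\lambda a)\phi_m+r_m.
\end{equation}
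Moreover $r_m/s$ converges in $C^\infty_{\rm loc}(U)$, and $\phi_m$ converges in $C^\infty_{\rm loc}(U\setminus|E|)$ to a function $\phi\in1+\cI\cA(U)$.
\end{proposition}

The proof occupies the next three subsections.

\subsection{The inverse series}
Choose finitely many pairs of concentric coordinate polydiscs $P_i\Subset P_i'$, centered on $|E|$, such that the $P_i$ cover $|E|$. We arrange that $y=s_ie^{\varphi_i}$ on a polydisc containing $\overline{P_i'}$, and that in a flat frame $s_i$ is a monomial $\prod z_\alpha^{b_\alpha}$. Let $\mathcal R_i$ be the space of holomorphic functions whose Taylor series contains no monomial divisible by $s_i$. On each concentric polydisc we have $\cO=\mathcal R_i\oplus s_i\cO$.

Consider the sections of $\chi\otimes\cI/\cI^{m+1}$ that are congruent to the $s_i$ modulo $\cI^2$. They form a finite-dimensional affine space, which is nonempty by formal flatness and Lemma \ref{lem:key}(2). The inverse limit of these spaces is therefore nonempty. Let $w$ be an element of it. Repeated division gives a unique expansion
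\begin{equation}\label{eq:inverse}
s_i=w\,\Gamma_i(w),\qquad\Gamma_i(t)=1+\sum_{m\geq1}\Gamma_{i,m}t^m,
\end{equation}
where $\Gamma_{i,m}\in\mathcal R_i$ is a section of $\chi^{-m}$, holomorphic near $\overline{P_i'}$.

If $\chi^m$ is trivial, replacing $w$ by $w(1+cw^m)$ subtracts the constant $c$ from $\Gamma_{i,m}$ and preserves the earlier coefficients. So we may assume that
\begin{equation}\label{eq:normal}
\Gamma_{1,m}\text{ vanishes at the center of $P_1$ whenever $\chi^m$ is trivial.}
\end{equation}

Write $[t^m]$ for the coefficient of $t^m$, and interpret $(\Gamma^\nu-1)/\nu$ as $\log\Gamma$ when $\nu=0$. For $m+\lambda\geq1$, define meromorphic sections $\Phi^\lambda_{i,m}$ and $\Psi^\lambda_{i,m}$ of $\chi^{-m}$ by
\begin{equation}\label{eq:Phi}
\Phi^\lambda_{i,m}=\frac{s_i^{-m}}{m+\lambda}+[t^m]\sum_{l\geq0}\frac{\Gamma_i(t)^{l+\lambda}-1}{l+\lambda}\Big(\frac t{s_i}\Big)^l=\Gamma_{i,m}+\Psi^\lambda_{i,m}.
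\end{equation}
Treating $s_i$ as an independent variable in \eqref{eq:inverse}, Lagrange inversion gives, for $j\geq1$,
\[
[s_i^j]\,\frac{\Gamma_i(w)^{m+\lambda}}{m+\lambda}=\frac1j\,[t^{j-1}]\,\Gamma_i'\,\Gamma_i^{m+\lambda-j-1}=[t^j]\,\frac{\Gamma_i^{m+\lambda-j}-1}{m+\lambda-j}.
\]
Taking $l=m-j$, we conclude that
\[
\Phi^\lambda_{i,m}\equiv\frac{w^{-m}(s_i/w)^\lambda}{m+\lambda}\pmod{\cI}.
\]
Since $w$ is global and $s_ie^{\varphi_i}=s_je^{\varphi_j}$, it follows that on overlaps
\begin{equation}\label{eq:cocycle}
\Delta^\lambda_{ij,m}:=e^{\lambda(\varphi_i-\varphi_j)}\Phi^\lambda_{i,m}-\Phi^\lambda_{j,m}\ \in\ \cI\otimes\chi^{-m}.
\end{equation}

\subsection{Majorants}
Put
\[
A_m=\max_i\sup_{P_i'}|\Gamma_{i,m}|,\qquad A_m'=\max_i\sup_{P_i}|\Gamma_{i,m}|,\qquad A(t)=\sum_{m\geq1}A_mt^m.
\]
For $c\geq1$, define $B^c_m$ by
\[
\sum_{m\geq1}B_m^ct^m=t+\frac{(t+A(t))^2}{1-c(t+A(t))}.
\]
Then $B_m^c\geq c^{m-2}$. Also $B^c_m$ is nondecreasing in $c$, and it is a polynomial in $A_1,\dots,A_{m-1}$ with nonnegative coefficients.

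\begin{lemma}\label{lem:est}
The following estimates hold with constants independent of $m$.
\begin{enumerate}
\item Given $\lambda\in\R$ and $\varepsilon>0$, there are $c,C$ such that $|\Psi^\lambda_{i,m}|\leq CB_m^c$ on $\overline{P_i'}\cap\{|s_i|\geq\varepsilon\}$.
\item There are $c,C$ such that $A_m\leq C(A_m'+B_m^c)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Regard the sum in \eqref{eq:Phi} as a function of $t$ and $g=\Gamma_i-1$. For $|s_i|\geq\varepsilon$ it is holomorphic and uniformly bounded on $\{|t|\leq\varepsilon/4,\ |g|\leq1/2\}$. It equals $g$ plus terms of total degree at least two. By the Cauchy estimates, these terms are majorized by $C(t+g)^2/(1-c(t+g))$ with $c=\max(2,4/\varepsilon)$. The term $s_i^{-m}/(m+\lambda)$ is bounded by $c^m\leq c^2B^c_m$.

(2) Let $x\in|E|\cap\overline{P_i'}$, and choose $j$ with $x\in P_j$. In the coordinates of $P_i'$, take a small polydisc $Q\Subset P_j$ centered at $x$. Then $W=Q\cap P_i'$ is a product of plane domains, and we may assume that none of them has $0$ on its boundary. So $s_i$ and $s_j$ do not vanish on the distinguished boundary of $W$.

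By \eqref{eq:cocycle}, the section $\Gamma_{j,m}+\Psi^0_{j,m}-\Psi^0_{i,m}$ is holomorphic near $\overline W$ and congruent to $\Gamma_{i,m}$ modulo $s_i$. By (1) and the maximum principle, it is bounded on $W$ by $A_m'+CB_m^c$. The Cauchy estimate in the single variable $z_\alpha$ then gives
\[
|\partial_{z_\alpha}^l\Gamma_{i,m}|\leq C(A_m'+B_m^c)\quad\text{on }W\cap\{z_\alpha=0\},\qquad 0\leq l<b_\alpha.
\]
Finitely many $Q$ cover $|E|\cap\overline{P_i'}$, so such a bound holds on all of $P_i'\cap\{z_\alpha=0\}$.

Let $T_\alpha$ be the operator that keeps the Taylor terms of degree less than $b_\alpha$ in $z_\alpha$. It is bounded for the supremum norm on $P_i'$, and we have just bounded $T_\alpha\Gamma_{i,m}$. On $\mathcal R_i$ we have
\[
\mathrm{id}=1-\prod_\alpha(1-T_\alpha)=\sum_\alpha\Big(\prod_{\beta<\alpha}(1-T_\beta)\Big)T_\alpha,
\]
and (2) follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop:div}}
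Suppose first that there are $c,C$ with $A_m\leq CB_m^c$ for all $m$. By induction, $A(t)$ is majorized by the solution of
\[
X=C\Big(t+\frac{(t+X)^2}{1-c(t+X)}\Big),\qquad X(0)=0,
\]
which converges by the implicit function theorem. By \eqref{eq:inverse}, $w$ then converges near $E$ to a section of $\chi$ with divisor $E$. This is excluded by hypothesis.

A diagonal argument therefore gives a sequence $m\to\infty$ along which $B_m^c/A_m\to0$ for every $c$. By Lemma \ref{lem:est}, along this sequence
\begin{equation}\label{eq:limits}
\liminf A_m'/A_m>0,\qquad \Psi^\lambda_{i,m}/A_m\to0\ \text{ locally uniformly on $P_i'\setminus|E|$, for every $\lambda$.}
\end{equation}

Pass to a subsequence along which $\chi^m$ converges to a flat bundle $\psi$. Then $\chi^m\otimes\psi^{-1}$ has a unit frame $e_m$ with $\nabla e_m=\gamma_me_m$, where $\gamma_m\in H$ and $\gamma_m\to0$. In suitable flat frames on $P_i'$, the $e_m$ tend smoothly to $1$. By Montel's theorem, we may assume that $e_m\Gamma_{i,m}/A_m$ converges on $P_i'$ to a holomorphic section $g_i\in\mathcal R_i$ of $\psi^{-1}$. By \eqref{eq:limits}, the $g_i$ are not all zero, and
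\[
e_m\Phi^\lambda_{i,m}/A_m\longrightarrow g_i\quad\text{on }P_i'\setminus|E|.
\]

Thus $e_m\Delta^\lambda_{ij,m}/(A_ms_j)$ converges on $(P_i'\cap P_j')\setminus|E|$. By \eqref{eq:cocycle} and the maximum principle, it converges in $C^\infty_{\rm loc}$ on all of $P_i'\cap P_j'$. For $\lambda=0$ this gives $g_i\equiv g_j$ modulo $\cI$. Hence the $g_i$ define an element of $H^0(E,\psi^{-1})$, which is nonzero because $\mathcal R_i\cap\cI=0$.

By Lemma \ref{lem:key}(2), $\psi$ is trivial and all the $g_i$ equal one constant $g\neq0$. If $\chi$ were torsion, $\chi^m$ would be trivial for large $m$ in our sequence, and \eqref{eq:normal} would give $g=0$. So $\chi$ is not torsion, and $\gamma_m\neq0$.

Finally, choose $\rho_i\in C_c^\infty(P_i')$ with $\sum\rho_i=1$ on a neighborhood $U$ of $|E|$, and put
\[
\phi_m=\frac{e_m}{gA_m}\sum_i\rho_i\,e^{\lambda\varphi_i}\Phi^\lambda_{i,m}.
\]
Then \eqref{eq:phi} holds with
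\[
r_m=\frac{e_m\,e^{\lambda\varphi_j}}{gA_m}\sum_i\Delta^\lambda_{ij,m}\,\dbar\rho_i\quad\text{on }U\cap P_j'.
\]
So $r_m/s$ converges, and $\phi_m\to\sum\rho_ie^{\lambda\varphi_i}\in1+\cI\cA$. \qed

\subsection{Cancelling the small divisor}
The proposition will be used through the following lemma. Except in the proof of Theorem \ref{thm:gamma}, we will take $\delta_m=\gamma_m$ and $\xi_m=\xi$.

\begin{lemma}\label{lem:cancel}
In the situation of Proposition \ref{prop:div}, let $\delta_m\in H\setminus\{0\}$ satisfy $\delta_m\to0$ and $\delta_m/|\delta_m|\to\delta$. Let $\xi_m\to\xi$ be a smoothly convergent sequence of $\cO(E)$-valued $(n,n-2)$-forms on a fixed neighborhood of $|E|$. Suppose that for some $\lambda\in\R$,
\[
\dbar\xi_m=(\delta_m-\gamma_m-\lambda a)\wedge\xi_m.
\]
Then $\Res(\delta\wedge\xi)=0$.
\end{lemma}

\begin{proof}
We view the $\xi_m$ as forms with poles on $E$. For reasons of type, only the $(0,1)$-part of a $1$-form contributes to its product with $\xi_m$. By \eqref{eq:phi},
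\[
\dbar(\phi_m\xi_m)=\delta_m\wedge\phi_m\xi_m+r_m\wedge\xi_m.
\]
The last term is smooth across $E$. So by \eqref{eq:stokes}, the form $\beta_m:=|\delta_m|^{-1}\delta_m\wedge\phi_m\xi_m$ has residue zero. It converges to $\delta\wedge\phi\xi$ away from $|E|$, and
\[
\dbar\beta_m=-|\delta_m|^{-1}\delta_m\wedge r_m\wedge\xi_m
\]
converges uniformly near $E$. Hence $\Res(\delta\wedge\phi\xi)=0$. Since $(\phi-1)\xi$ is smooth, the lemma follows.
\end{proof}

\section{Completion of the proofs}

\subsection{Proof of Theorem \ref{thm:flat}}
One implication is trivial, so assume that $N_D$ is flat. By Proposition \ref{prop:formal}, $D$ is formally flat. Replace $D$ by the primitive divisor proportional to it. This changes $q$, but the inequality $q\leq p$ is no longer needed. Choose $y$ and $\Omega$ as in \eqref{eq:Omega} for the new divisor. Let $E=\pi^*D$ be as in Section \ref{sec:prelim}, and let $H$ consist of forms pulled back from a neighborhood of $|D|$.

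Suppose that $\cO(E)$ is not flat near $E$. Take $\gamma_m$ from Proposition \ref{prop:div}, and pass to a subsequence with $\gamma_m/|\gamma_m|\to\gamma\neq0$. Put $\psi=\chi\otimes\kappa^{-1}$. If $v$ is a $\psi$-valued $(0,n-2)$-form satisfying \eqref{eq:monomial}, then $\xi=y^{-1}\pi^*\Omega\wedge v$ is a smooth $\cO(E)$-valued form with
\[
\dbar\xi=(\tau+\mu-1)\,a\wedge\xi.
\]
Lemma \ref{lem:cancel}, with $\lambda=1-\tau-\mu$, gives $\Res(\gamma\wedge\xi)=0$.

This residue depends only on the class of $v$ in $H^{n-2}(E,\psi)$. By Lemma \ref{lem:key} it vanishes for all classes, and in particular for those pulled back from $D$. So $\gamma^{0,1}$ pairs to zero with $H^{n-2}(D,K_M(D))$. By \eqref{eq:serre} and \eqref{eq:inj} we get $\gamma=0$, a contradiction.

Hence $\cO_M(D)$ is flat near $D$. It is Hermitian semipositive by Lemma \ref{lem:patch}. \qed

\subsection{Proof of Theorem \ref{thm:smooth}}
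Let $\Omega_M$ be a meromorphic $n$-form with divisor $-D$. Choose $L=\cO_M(kD)\otimes\psi$ near $D$, with $\psi$ flat and $L|_D$ globally generated. Let $f:D\to Z$ be the Stein factorization of the associated map, so that $L|_D=f^*G$ with $G$ ample. If $Z$ is a point, then $N_D$ is flat and Theorem \ref{thm:flat} applies. So assume that $\dim Z\geq1$.

\begin{lemma}\label{lem:extend}
Every $\sigma\in H^0(D,L)$ extends to $(k+1)D$.
\end{lemma}

\begin{proof}
The extendable sections form a linear subspace. By Bertini's theorem we may therefore assume that the divisor $\Sigma\subset D$ of $\sigma$ is smooth. Suppose that $\sigma$ has been extended to $jD$, where $1\leq j\leq k$. Represent the extension by a smooth section, still called $\sigma$, with $\dbar\sigma\in\cI^j\cA^{0,1}(L)$. By \eqref{eq:serre}, it extends to $(j+1)D$ provided that
\begin{equation}\label{eq:obs}
\Res\big(s^{-j}\,\dbar\sigma\wedge\Omega_M\wedge v\big)=0\quad\text{for all }[v]\in H^{n-2}(D,L^{-1}(jD)).
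\end{equation}

If $j=k$, then by (H) we may take $v$ to be the $(0,n-2)$-part of a closed $\psi^{-1}$-valued form near $D$. The form in \eqref{eq:obs} is then $\dbar(s^{-k}\sigma\,\Omega_M\wedge v)$, and its residue vanishes.

Let $j<k$. Where $\sigma\neq0$, the local branches of $\sigma^{j/k-1}$, taken in flat frames of $\psi$, span a unitary local system $\bL$ of sections of $L^{-1}(jD)$. Give $D$ the orbifold structure of order $k$ along $\Sigma$. These branches are then flat frames of the orbifold line bundle $L^{-1}(jD)|_D\otimes\cO((1-j/k)\Sigma)$. Its sheaf of invariant holomorphic sections is $L^{-1}(jD)|_D$, and its sheaf of invariant parallel sections is $\bL$ extended by zero. By (H), the map
\[
H^{n-2}_c(D\setminus\Sigma,\bL)\longrightarrow H^{n-2}(D,L^{-1}(jD))
\]
is surjective.

We may therefore take $v$ to be the $(0,n-2)$-part of $\sigma^{j/k-1}v_0$, where $v_0$ is closed, compactly supported in $D\setminus\Sigma$, and extended near $D$ by a retraction. On a small enough neighborhood, $\sigma$ does not vanish on the support of $v_0$. The form in \eqref{eq:obs} equals $\frac kj\,\dbar(s^{-j}\sigma^{j/k}\,\Omega_M\wedge v_0)$, so its residue vanishes.
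\end{proof}

\noindent\textbf{Case 1:} $H^1(D,L(-jD))=0$ for all $j>k$.

Let $\sigma\in H^0(D,L)$ have smooth divisor $\Sigma$. By the lemma and the assumption, $\sigma$ extends compatibly to all $jD$. We will extend it holomorphically to a neighborhood of $D\setminus\Sigma$.

Let $\pi:M'\to M$ be a composition of blowups over $\Sigma$ which transforms the ideal $(s^k,\sigma)$ into an invertible ideal $\cO(-R)$, and such that $\pi^*D$ has simple normal crossing support. Let $E$ be the connected component of the effective divisor $k\pi^*D-R$ that contains the strict transform $D'$ of $D$.

Let $\sigma_i$ be local holomorphic lifts of the extension of $\sigma$ to $kmD$. Along $|E|$, each $\sigma_i$ generates $\cO(-R)$. So $s^k/\sigma_i$ is a local section of $\pi^*\psi^{-1}$ with divisor $E$, and the ratio of two such sections is $1$ modulo $\cO(-mE)$. Thus $E$ is formally flat.

We claim that $\cO(E)$ is flat near $E$. If not, apply Proposition \ref{prop:div} to the primitive divisor proportional to $E$. Here we choose $H$ to contain the pullbacks of forms representing $H^1(D,\ii\,\R)$. A fixed power of $\chi$ lies in the closed subgroup $\pi^*H^1(D,U(1))$, so for large $m$ the class of $\gamma_m$ lies in its Lie algebra. Hence a subsequence of $\gamma_m/|\gamma_m|$ tends to $\pi^*\gamma$, where $\gamma\neq0$ in $H^1(D,\ii\,\R)$.

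The form $\pi^*\Omega_M$ has logarithmic poles. Its residue along an exceptional divisor is locally the pullback of an $(n-1)$-form by a map of smaller rank, so it vanishes. Thus the only pole is along $D'$. For any closed $(n-2)$-form $v_0$ near $D$, Lemma \ref{lem:cancel} therefore applies to $\xi=\pi^*(\Omega_M\wedge v_0)$ with $\lambda=0$. Since $\pi^*\gamma\wedge\xi$ is smooth and closed away from $D'$, its residues along $E$ and along $\pi^*D$ agree. Hence
\[
\Res(\gamma\wedge\Omega_M\wedge v_0)=0.
\]
By (H), \eqref{eq:serre} and \eqref{eq:inj}, this gives $\gamma=0$. The claim follows.

So there is a holomorphic section $w$ of $\pi^*\psi^{-1}$ near $E$ with divisor $E$. The functions $w\sigma_i/s^k$ glue to a nonzero constant on $|E|$, which we may take to be $1$. Then $\tilde\sigma=s^k/w$ is the desired extension of $\sigma|_{D\setminus\Sigma}$.

Now take finitely many such sections $\sigma_\alpha$ with no common zero. Lemma \ref{lem:patch} applies to
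\[
W_\alpha=\{|\sigma_\alpha|>\tfrac12\max\nolimits_\beta|\sigma_\beta|\}\subset D,\qquad h_\alpha=\tfrac1k\log|\tilde\sigma_\alpha|^2,
\]
and this finishes Case 1.

\medskip
\noindent\textbf{Case 2:} $H^1(D,L(-jD))\neq0$ for some $j>k$.

We first show that $Z$ is a curve and that $N_D$ is semiample. Put $P=L^{-1}(jD)|_D$. Since $P^k=f^*G^{j-k}\otimes\psi^{-j}$, the bundle $P$ has a metric whose curvature $\Theta\geq0$ is a positive multiple of a pulled back Fubini--Study form. Let $u\neq0$ be a harmonic $P^{-1}$-valued $(0,1)$-form. In unitary frames diagonalizing $\Theta$, with eigenvalues $\Theta_\alpha$, the Bochner--Kodaira identity \cite[Chapter VII]{De} reads
\[
0=\|\nabla^{1,0}u\|^2+\int_D\sum_{\alpha\neq\beta}\Theta_\alpha|u_\beta|^2.
\]
So $\overline u$ is a nonzero holomorphic $P$-valued $1$-form. The vanishing of the integral then shows that $\Theta$ has generic rank one and that $\overline u$ is proportional to $df$.

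Thus $Z$ is a smooth curve, and $P$ has a nonzero section on a general fiber $F$. It follows that $\psi^j|_F$ is trivial. The sequence $H_1(F,\mathbb Q)\to H_1(D,\mathbb Q)\to H_1(Z,\mathbb Q)$ is exact, so a power of $\psi$ is pulled back from $Z$. After changing $k$ and $G$, we may therefore assume that $L=\cO_M(kD)$ and that $G$ is very ample.

Next we extend $f$ near an arbitrary fiber $F=f^{-1}(z_0)$. Choose sections $\sigma_0,\sigma_1$ of $G$ such that $\sigma_0(z_0)\neq0$ and $z=\sigma_1/\sigma_0$ is a coordinate centered at $z_0$. By Lemma \ref{lem:extend} applied to $L^l$, the sections $\sigma_0^l$ and $\sigma_0^{l-1}\sigma_1$ extend to $klD$. Taking an $l$-th root and a quotient, we see that near $F$ both $\sigma_0$ and $\sigma_1$ extend to $klD$, for every $l$.

Their extensions to each infinitesimal neighborhood of $F$ in $M$ thus form nonempty finite-dimensional affine spaces. Passing to the inverse limit, we obtain extensions $\hat\sigma_0,\hat\sigma_1$ to the formal neighborhood of $F$. Put
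\[
\hat g=(\hat\sigma_1/\hat\sigma_0,\ s^k/\hat\sigma_0),
\]
and let $\mathfrak b$ be the ideal generated by its two components. It defines a compact subspace of codimension two with support $|F|$. The components therefore form a regular sequence, and the equations $\hat g=t$ define a flat formal deformation of this subspace over $\C[[t_1,t_2]]$.

Such deformations are classified by the Douady space of $M$ \cite{Do}. By Artin's theorem \cite{Ar}, a formal map to a complex space agrees to any given order with a convergent one. So there is a convergent deformation that agrees with ours modulo $(t)^2$. By flatness it has local equations $t=g'(x)+O(|t|^2)$, where $g'$ is holomorphic and $g'\equiv\hat g$ modulo $\mathfrak b^2$. By the implicit function theorem it is the graph of a holomorphic map $g=(g_1,g_2)$, defined near $F$, with $g\equiv\hat g$ modulo $\mathfrak b^2$.

Since $g^{-1}(0)$ is compact, $g$ is proper after shrinking. By Grauert's comparison theorem \cite{Gr}, the completion of $(g_*L)_0$ is $\varprojlim H^0(L/\mathfrak b^lL)$. Hence $L$ has a holomorphic frame near $F$, congruent to $\hat\sigma_0$ modulo $\mathfrak b$. On $D$, this frame is the pullback of a local frame of $G$, and $g_1$ is the pullback of a local coordinate $z+O(z^2)$. Using this frame and $g_1$, we find a disc $V\ni z_0$ such that every smooth subharmonic weight on $G$ near $\overline V$ extends to a smooth plurisubharmonic weight on $L$ near $f^{-1}(\overline V)$.

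Cover $Z$ by finitely many such discs $V_\alpha$, with a subordinate partition of unity $\rho_\alpha$. Let $h$ be a weight of positive curvature on $G$. For small $\varepsilon>0$ the weights $h+\varepsilon\rho_\alpha$ are subharmonic. Their extensions, divided by $k$, satisfy the hypothesis of Lemma \ref{lem:patch} with $W_\alpha=f^{-1}(V_\alpha)$. \qed

\subsection{Proof of Corollary \ref{cor:ricci}}
If $K_M|_D$ is flat, apply Theorem \ref{thm:flat} and Yau's theorem. The converse combines arguments of Koike \cite{Ko2} and Koike--Takakura \cite[Theorem 1.1]{KT2}, which we recall.

Take a metric on $\cO_M(D)$ with curvature $\Theta\geq0$, and let $\varphi=\log|s|^2$ in this metric. The smooth form $\Theta'=\Theta+\ii\,\partial\dbar\log(1+e^\varphi)$ is given away from $|D|$ by
\[
\Theta'=\frac{\Theta}{1+e^\varphi}+\frac{e^\varphi}{(1+e^\varphi)^2}\,\ii\,\partial\varphi\wedge\dbar\varphi.
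\]
Since $\int\Theta\wedge\Theta'\wedge\omega^{n-2}=0$, the form $\Theta=-\ii\,\partial\dbar\varphi$ vanishes on the complex tangent spaces of the regular level sets of $\varphi$. So for a regular value $c<\max\varphi$, the neighborhood $V=\{\varphi<c\}$ has Levi-flat boundary.

Choose a curvature form $\Theta_0$ of $\cO_M(D)$ with compact support in $V$. By solving a Dirichlet problem, find $u$ vanishing on $\partial V$ such that $\Theta_1=\Theta_0+\ii\,\partial\dbar u$ has zero trace on $V$. By Stokes' theorem,
\[
\int_V\Theta_1^2\wedge\omega^{n-2}=\int_M\Theta_0^2\wedge\omega^{n-2}=0,
\]
because the boundary term is a multiple of the trace of the Levi form. The left side is a negative multiple of $\|\Theta_1\|^2$. Hence $\Theta_1=0$, and $K_M$ is flat near $D$. \qed

\subsection{Proof of Theorem \ref{thm:gamma}}
We may assume that $D$ is connected and primitive, with simple normal crossing support. Suppose that $\cO_M(D)$ is not flat near $D$. As in \cite{KT1}, we first dispose of the case where a power of $\chi$ extends to $M$. That step adapts arguments of \cite{Ne,CLPT}.

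We begin with an observation. Let $F$ be a flat bundle on $M$, and let $\eta$ be a $d$-closed $F$-valued $(0,1)$-form whose class vanishes in $H^1(D,F)$. By (H), $\eta$ pulls back to zero on each component of $|D|$. Its local primitives can therefore be normalized to vanish on $|D|$, and they then glue. Thus $\eta=dg$ near $D$, where $g$ is antiholomorphic and vanishes on $|D|$.

\medskip
\noindent\textbf{Step 1:} No positive power of $\chi$ extends to a flat bundle on $M$.

Suppose that $F$ extends $\chi^{-k}$. Let $y$ be a flat equation of order $k+1$, and let $\theta$ be a cutoff function equal to $1$ near $D$. Then $\dbar(\theta y^{-k})$ extends to a $\dbar$-closed section of $\cI\cA^{0,1}(F)$ on $M$. Write it as $\eta+\dbar u$ with $d\eta=0$. The observation applies to $\eta$, so $y^{-k}-u-g$ is a meromorphic section of $F$ near $D$ with divisor $-kD$. This makes $\cO_M(D)$ flat near $D$, a contradiction.

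\medskip
\noindent\textbf{Step 2:} The map $H^1(M,\cO_M)\to H^1(D,\cO_D)$ is injective.

Otherwise the observation gives a nonzero holomorphic function $\overline g$ near $D$ that vanishes on $|D|$. Its leading term is a nonzero section of $\cI^j/\cI^{j+1}\simeq\chi^{-j}|_D$ for some $j$. By Lemma \ref{lem:key}(2), $j\geq1$ and $\chi^j$ is trivial, contrary to Step 1.

Since also $H^0(D,\cO_D)=\C$, we get $H^1(M,\cI)=0$. By duality, $H^{n-1}(M,K_M(D))=0$.

\medskip
\noindent\textbf{Step 3:} We derive a contradiction.

By Step 2 we can choose $H=H_0\oplus H_1$, where $H_0$ consists of the imaginary harmonic $1$-forms on $M$. Decompose the forms of Proposition \ref{prop:div} accordingly, as $\gamma_m=\eta_m+\delta_m$. By Step 1 we have $\delta_m\neq0$, so we may assume that $\delta_m/|\delta_m|\to\delta\in H_1\setminus\{0\}$.

Let $\xi$ be any $\dbar$-closed $\cO_M(D)$-valued $(n,n-2)$-form on $M$. Put $\dbar_m=\dbar+\eta_m^{0,1}\wedge$. By Step 2 the Laplacian of $\dbar$ is invertible in bidegree $(n,n-1)$. Since $\eta_m\to0$, the Laplacians $\Box_m$ of $\dbar_m$ are invertible there for large $m$, with uniform elliptic estimates. Hence
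\[
\xi_m=\xi-\dbar_m^{\,*}\,\Box_m^{-1}\,\dbar_m\xi
\]
satisfies $\dbar_m\xi_m=0$ and $\xi_m\to\xi$. Lemma \ref{lem:cancel}, with $\lambda=0$, gives
\[
0=\Res(\delta\wedge\xi)=\int_M\dbar(\theta\delta^{0,1})\wedge\xi.
\]

By Serre duality on $M$, the connecting map $H^1(D,\cO_D)\to H^2(M,\cI)$ kills $\delta^{0,1}$. So $\delta^{0,1}=\eta^{0,1}$ in $H^1(D,\cO_D)$ for some $\eta\in H_0$. By \eqref{eq:inj} we get $\delta\in H_0\cap H_1=0$, a contradiction. \qed

\subsection{Proof of Corollary \ref{cor:stein}}
By Theorem \ref{thm:flat}, near $D$ there is a holomorphic section $w$ of a flat bundle with divisor $D$. For small $\varepsilon>0$, the set $\{|w|=\varepsilon\}$ is a compact subset of $M\setminus|D|$ that contains a germ of complex hypersurface through each of its points. A strictly plurisubharmonic function on $M\setminus|D|$ could not attain a maximum on this set, so no such function exists. \qed

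\subsection{Proof of Remark \ref{rem:sharp}}\label{sec:examples}
In both examples $M$ is the germ of a quotient along a hypersurface on which the group acts freely, properly and cocompactly.

The first is a local variant of Serre's example (see \cite[\S1.1]{CLPT}). Fix $j\geq1$. Let $M$ be the quotient of $\C^2$, near $\{w=0\}$, by
\[
(z,w)\mapsto(z+1,w),\qquad(z,w)\mapsto\big(z+\ii,\ w(1+w^j)^{-1/j}\big),
\]
and let $C$ be the elliptic curve $\{w=0\}$. The second map sends $w^{-j}$ to $w^{-j}+1$. Hence $d(w^{-j})\wedge dz$ is invariant, $K_M\simeq\cO_M(-(j+1)C)$, and $\cO_M(C)$ is trivial on $jC$.

If $\cO_M(C)$ were flat near $C$, there would be an invariant function $\sum_{l\geq-j}c_l(z)w^l$ with $c_{-j}\neq0$. The $c_l$ with $l<0$ would be constant, and we would have
\[
c_0(z+1)=c_0(z),\qquad c_0(z+\ii)=c_0(z)-c_{-j}.
\]
No entire function satisfies these equations. Taking $D=jC$ proves the first assertion of the remark, and taking $D=(j+1)C$ proves the second.

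The second example is built on a threefold of Nakamura's type \cite{Na}. Write $u\mapsto u'$ for the automorphism of $\Z[\ii,\sqrt2]$ that fixes $\ii$ and changes the sign of $\sqrt2$. Let $\Lambda\subset\C^2$ be the lattice of pairs $(u,u')$. Put $\alpha=3+2\sqrt2$, so that $\alpha'=\alpha^{-1}$. Let $\Lambda\rtimes\Z$ act on $\C^*\times\C\times\C^2$ by
\begin{align*}
(x,t,z)&\mapsto(xe^{t\overline\ell_1},\ t,\ z+\ell),\qquad\ell=(\ell_1,\ell_2)\in\Lambda,\\
(x,t,z_1,z_2)&\mapsto(\alpha x,\ \alpha^{-1}t,\ \alpha z_1,\ \alpha^{-1}z_2).
\end{align*}
Let $M$ be the quotient near $\{t=0\}$, and let $D$ be the image of this hypersurface. The form $\frac{dx}x\wedge\frac{dt}t\wedge dz_1\wedge dz_2$ is invariant, so $D$ is a smooth compact anticanonical divisor. The function $xt$ is invariant modulo $t^2$, so $N_D$ is trivial.

If $\cO_M(D)$ were flat near $D$, there would be an invariant function $xt(1+c(x,z)t+\cdots)$. Then $c(x,z+\ell)=c(x,z)-\overline\ell_1$ for all $\ell\in\Lambda$. The $z$-derivatives of $c$ would be periodic, so $c$ would be affine in $z$. This is impossible, because $\ell\mapsto\overline\ell_1$ is not complex linear. \qed

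\end{document}
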